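\documentclass{amsart}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}

\title{Anderson localization of edge states along domain walls}
\author{Claude}
\date{Autonomous unpublished manuscript}

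\begin{document}

\begin{abstract}
We study continuum Dirac and Schr\"odinger operators with a periodic edge, such as a family of parallel domain walls, under a random alloy-type perturbation of any strength. We prove that if one periodic configuration of the disorder leaves one energy of the bulk gap outside the spectrum, then almost surely the spectrum in the whole bulk gap is pure point, with exponentially decaying eigenfunctions. Dynamical localization holds off a closed countable set of energies.

It follows that arbitrarily weak disorder localizes all edge states of a two-dimensional Dirac operator with an even number of domain walls. For a generic impurity profile the same is true of every edge with zero spectral flow, including the valley Hall edges of honeycomb Schr\"odinger operators. The disorder may fill the plane, provided it keeps the bulk gap open. We also obtain pure point spectrum at all energies for the Anderson model on a continuum strip or waveguide.

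The proof uses no transfer matrices. A Schur complement reduction and a parity argument show that weak periodic perturbations remove the propagating modes two at a time. A fractional moment argument then turns rare occurrences of such perturbations into localization.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

An interface between two insulating media can guide waves. If the structure is periodic along the interface, the guided waves, or \emph{edge states}, form bands inside a spectral gap of the bulk. Fefferman, Lee-Thorp and Weinstein \cite{FLW} constructed such states for honeycomb Schr\"odinger operators with a domain wall. Their transverse profile is governed by the Dirac operator $\mathcal D_\kappa=i\sigma_3\partial_y+\kappa(y)\sigma_1$. Lu, Watson and Weinstein \cite{LWW} analyzed $\mathcal D_\kappa$ when the mass $\kappa$ passes $n$ times between the values $\pm\kappa_\infty$, at walls a large distance $2\delta$ apart. They found $n$ eigenvalues of size $O(e^{-2\kappa_\infty\delta})$, with zero among them exactly when $n$ is odd. They also observed that only the zero mode is protected: the others can be removed by a suitable large deformation of $\kappa$.

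The practical appeal of edge states is that they may carry energy past imperfections. Real imperfections are small and random, and they occur along the entire edge. The relevant invariant is the \emph{spectral flow}, the number of right-moving modes minus the number of left-moving ones. For quantum Hall systems, a nonzero flow is known to force absolutely continuous spectrum in the presence of disorder \cite{FGW,BW}. But the flow vanishes for an even number of walls. It also vanishes for every Schr\"odinger operator $-\Delta+V$ with real $V$, and so for the valley Hall edges of \cite{FLW,DW}. Strong backscattering has been measured on photonic edges of this kind \cite{Ros}.

\medskip
\noindent\emph{Question: Can edge states with zero spectral flow still propagate when the edge is weakly disordered?}
\medskip

We show that they cannot. The following statements hold for alloy-type disorder with a bounded single-site density, however weak the disorder is.
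\begin{enumerate}
\item[(a)] For the two-dimensional Dirac operator with an even number of parallel walls, of any shape and spacing, the whole edge spectrum is localized (Corollary \ref{cor:dirac}).
\item[(b)] For every periodic Dirac or Schr\"odinger edge with zero spectral flow, the whole edge spectrum is localized, provided the impurity profile lies in an open dense set (Theorem \ref{th:flow}).
\item[(c)] The Anderson model on a continuum strip or waveguide, with any periodic background, has pure point spectrum at all energies (Corollary \ref{cor:guide}).
\end{enumerate}
Statement (b) is a converse to topological protection: generically, the spectral flow is the only obstruction to localization. Statements (a) and (b) extend to disorder which fills the plane (Theorem \ref{th:plane}). All three come from a single result, Theorem \ref{th:main}:
\begin{quote}
\it If some periodic configuration of the disorder opens a gap in the edge spectrum at one energy, then the random operator is localized throughout the bulk gap.
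\end{quote}

The proof has a deterministic half and a probabilistic half (Section \ref{sec:strategy}). In the first, we show that a gap at one energy lets us open a gap at any other energy, with countably many exceptions. A band which cannot cross the given gap must turn back. A parity argument then shows that an impurity couples its right-moving and left-moving ends. A Schur complement reduction to a finite matrix converts this coupling into a weak periodic perturbation with fewer propagating modes, and we repeat until none is left (Appendix \ref{ap:gaps}). In the second half, we note that a random potential contains long stretches which imitate the gapped configuration. These act as barriers, and we prove that they localize however rare they are (Appendix \ref{ap:loc}).

Localization at every disorder strength is well understood when there are finite-dimensional transfer matrices: on the line \cite{DSS}, on lattice strips \cite{KLS}, and for certain systems of ordinary differential equations \cite{Bou}. Disordered edges have been studied through models with finitely many channels \cite{SSB} and, by Bal \cite{Bal}, in a diffusion limit for the propagating modes. An edge in the plane or a continuum strip has infinitely many evanescent channels. For these, the localization theorems known to us concern energies near a spectral boundary \cite{KS,BNSS}; the survey \cite{Bou} discusses the strip as an open problem. The closest earlier result is that of Jak\v si\'c and Molchanov \cite{JM}. They proved localization at any coupling for the surface waves of the discrete half-plane Laplacian, which reduce to a scalar equation on the boundary.

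Several of our tools have well-known sources. Simon and Spencer \cite{SS} used rare gapped stretches to exclude absolutely continuous spectrum. Fractional moments and their finite-volume criteria come from \cite{AM,ASFH,AENSS}. The comparison with a gapped reference operator follows \cite{BNSS}, and the use of spectral averaging goes back to \cite{SW}. The removal of modes is in the spirit of Krein's theory of parametric resonance \cite{YS}. Lemma \ref{lem:borg} is a matrix analogue of Borg-type theorems \cite{CG}. The parity argument is the one which solves the mountain climbing problem \cite{GPY}.

\subsection{Notation}
Points of $\Omega=\R\times\Sigma$ are written $\bx=(x,y)$, with $x$ the coordinate along the edge. The Hilbert space $\mathcal H$ is $L^2(\Omega)$ or $L^2(\Omega;\CC^2)$, and $\sigma_1,\sigma_2,\sigma_3$ are the Pauli matrices. We write $\ip fg=\int_\Omega\bar f\cdot g$ whenever the integral converges. A \emph{potential} is a bounded function with real or Hermitian matrix values. The indicator function of $\{n\le x<n+1\}$ is $\chi_n$. Positive constants $c,C$ may change from line to line, including the constant $c$ in
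\[
\varpi(L):=\exp\big(-cL/\log(2+L)\big).
\]

\section{Statement of results}\label{sec:results}

\subsection{Periodic edges and their modes}

\begin{definition}[Edge operator]
An \emph{edge operator} $H_0$ is an operator of one of the following types, with coefficients of period $1$ in $x$.
\begin{enumerate}
\item[(D)] $\Sigma=\R$ and $H_0=-i\sigma_2\partial_x+i\sigma_3\partial_y+V_0$, where $V_0$ is a potential.
\item[(S)] $\Sigma\subset\R^{d-1}$ is open and connected, and $H_0=(-i\nabla-A)^2+V_0$ with Dirichlet conditions. Here $V_0$ is a potential, and $A$ is real and $C^1$, with $A$ and $\nabla A$ bounded.
\end{enumerate}
\end{definition}

We use three standard properties of $H=H_0+V$, valid for any potential $V$.
\begin{enumerate}
\item[(P1)] If $f$ is bounded and vanishes at infinity, then $f(H\pm i)^{-1}$ is compact.
\item[(P2)] If $z\notin\sigma(H)$, then $\|e^{\mu\varphi}(H-z)^{-1}e^{-\mu\varphi}\|\le C$ for all $1$-Lipschitz $\varphi$. The constants $\mu,C>0$ depend only on $H_0$ and on bounds for $\|V\|$, $|z|$ and $1/\dist(z,\sigma(H))$. This is the Combes--Thomas estimate \cite{CT}.
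\item[(P3)] A solution of $(H-E)\psi=0$ in $\Omega$ is continuous. If it vanishes on a ball, it vanishes identically \cite{Aro,BMW}.
\end{enumerate}

If $V$ has integer period $P$ in $x$, let $H(k)$ be the Floquet fiber of $H$. It acts on functions with $\psi(x+P,y)=e^{ik}\psi(x,y)$, normed in $L^2([0,P]\times\Sigma)$.

\begin{definition}[Bulk gap]
A bounded open interval $I$ is a \emph{bulk gap} if, for every $k\in\R$, it contains no essential spectrum of $H_0(k)$.
\end{definition}

If $\Sigma$ is bounded, every bounded open interval is a bulk gap. If $\Sigma=\R$, suppose that the coefficients of $H_0$ converge, uniformly as $y\to\pm\infty$, to those of operators $H_\pm$ of the same type (for type (S), this includes $\nabla A$). We call $H_\pm$ the \emph{bulk operators}. Every bounded open interval disjoint from $\sigma(H_+)\cup\sigma(H_-)$ is then a bulk gap.

Fix a bulk gap $I$. Let $H=H_0+V$, where $V$ has period $P$ and tends to zero as $|y|\to\infty$. By Weyl's theorem, the spectrum of $H(k)$ in $I$ is discrete. By analytic perturbation theory \cite[Ch.~VII]{Kato}, it is given near each point of $\R\times I$ by finitely many real analytic \emph{bands} $e_a(k)$, with analytic orthonormal eigenfunctions. For $E\in I$, the \emph{number of modes} is
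\[
N(H,E):=\sum_{k\in[0,2\pi)}\dim\ker(H(k)-E).
\]
It does not depend on which period $P$ is used. It vanishes if and only if $E\notin\sigma(H)$.

We call $E$ \emph{regular} (for $H$ and $P$) if every band has nonzero slope at height $E$, and no two bands with slopes of opposite sign meet at that height. By analyticity, all but countably many $E\in I$ are regular. At a regular energy $N=N(H,E)$ is finite. There are then $N$ normalized \emph{modes} $\psi_a$, with phases $k_a\in[0,2\pi)$ and velocities $v_a=e_a'(k_a)\ne0$. A mode is \emph{right-moving} if $v_a>0$ and \emph{left-moving} if $v_a<0$. The \emph{spectral flow} is
\[
\nu:=\sum_a\operatorname{sgn}v_a .
\]
It is unchanged when $P$ is replaced by a multiple, and it is a homotopy invariant \cite{BLP}. Hence it depends only on $H_0$ and $I$.

\subsection{The random potential and the gap assumption}

Fix $\alpha>0$.

\begin{definition}[Profile]
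A \emph{profile} is a potential $u$ such that $0\le u\le Ce^{-\alpha|\bx|}$ on $\Omega$, and $u\ge c>0$ on some ball in $\Omega$. The set of profiles carries the metric given by the norm $\|e^{\alpha|\bx|}u\|_\infty$.
\end{definition}

The support of a profile may be arbitrarily small. Let $u_n(x,y)=u(x-n,y)$ and
\begin{equation}\label{eq:model}
H_\omega:=H_0+\sum_{n\in\Z}\omega_nu_n .
\end{equation}
The $\omega_n$ are independent and identically distributed. Their law has a bounded density, and its support is a compact interval $S$. We impose no condition on the length of $S$.

\begin{definition}[Localization]\label{def:loc}
We say that $H_\omega$ is \emph{localized in $I$} if the following hold.
\begin{enumerate}
\item Almost surely the spectrum of $H_\omega$ in $I$ is pure point, and each eigenfunction $\psi$ with eigenvalue in $I$ satisfies $e^{c|\bx|}\psi\in\mathcal H$ for some $c>0$.
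\item There is a nonrandom, countable, relatively closed set $\mathcal E\subset I$ with the following property. For each compact $K\subset I\setminus\mathcal E$ there are $c,C>0$ such that, for all $n,m\in\Z$ and $\phi=\chi_m\phi\in\mathcal H$,
\begin{equation}\label{eq:dyn}
\EE\,\sup_{t\in\R}\big\|\chi_ne^{-itH_\omega}\one_K(H_\omega)\phi\big\|^2\le C\varpi(|n-m|)\,\|\phi\|^2 .
\end{equation}
\end{enumerate}
\end{definition}

By \eqref{eq:dyn}, all moments of the position along the edge stay bounded in time.

\begin{assumption}[Gap at one energy]\label{as:gap}
There are a periodic sequence $\omega^*\in S^\Z$ and an energy $E_*\in I$ such that $E_*\notin\sigma(H_{\omega^*})$.
\end{assumption}

\begin{theorem}\label{th:main}
Let $H_0$ be an edge operator, $I$ a bulk gap and $u$ a profile. If Assumption \ref{as:gap} holds, then $H_\omega$ is localized in $I$.
\end{theorem}

\begin{remark}
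If $0\in S$, a Weyl sequence argument gives $\sigma(H_0)\subset\sigma(H_\omega)$ almost surely. So the disorder does not remove the edge bands. It turns them into dense point spectrum.
\end{remark}

\subsection{Domain walls, waveguides and honeycomb edges}

\begin{corollary}[An even number of walls]\label{cor:dirac}
Let $\kappa$ be real and bounded, with $\kappa(y)\to\kappa_\infty>0$ as $y\to\pm\infty$, and let $H_0=-i\sigma_2\partial_x+\mathcal D_\kappa$. If $0\in S$, then for every profile $H_\omega$ is localized in $(-\kappa_\infty,\kappa_\infty)$.
\end{corollary}

\begin{proof}
The interval is a bulk gap. The solutions of $\mathcal D_\kappa f=0$ are spanned by the pointwise orthogonal functions $(1,\pm i)^\top\exp(\mp\int_0^y\kappa)$, and neither lies in $L^2$. Since $0$ is not in the essential spectrum, $\mathcal D_\kappa$ is invertible. As $\sigma_2$ anticommutes with $\mathcal D_\kappa$, we have $H_0^2=-\partial_x^2+\mathcal D_\kappa^2$. Thus Assumption \ref{as:gap} holds with $\omega^*=0$ and $E_*=0$.
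\end{proof}

For the two walls of \cite{LWW}, the edge bands $\pm(\xi^2+E_+^2)^{1/2}$, $\xi\in\R$, cover the whole bulk gap except for a window of half-width $E_+\asymp e^{-2\kappa_\infty\delta}$. This exponentially small splitting is enough to localize the edge states at every energy.

\begin{corollary}[Waveguides]\label{cor:guide}
Let $H_0$ be of type \emph{(S)} with $\Sigma$ bounded. For every profile, $H_\omega$ is localized in every bounded open interval.
\end{corollary}

\begin{proof}
Take $\omega^*$ constant. Enlarge the interval until it contains an energy below $\sigma(H_{\omega^*})$.
\end{proof}

The edge bands of a valley Hall structure may cross the whole bulk gap, so that the gap in Assumption \ref{as:gap} has to be created by the impurities. The next theorem says when this is possible.

\begin{theorem}[Zero spectral flow]\label{th:flow}
Let $H_0$ be an edge operator with bulk gap $I$ and spectral flow $\nu$.
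\begin{enumerate}
\item If $\nu=0$, then Assumption \ref{as:gap} holds, and so $H_\omega$ is localized in $I$, for an open dense set of profiles. If $\nu\neq0$, the assumption holds for no profile.
\item Let $0$ be an interior point of $S$. Suppose that at one regular energy $H_0$ has exactly two modes, $\psi_+$ right-moving and $\psi_-$ left-moving. Then Assumption \ref{as:gap} holds for every profile with $\ip{\psi_+}{u\psi_-}\ne0$.
\end{enumerate}
\end{theorem}

If $H_0=-\Delta+V_0$, complex conjugation exchanges right-moving and left-moving modes, so $\nu=0$. Part (1) therefore covers honeycomb Schr\"odinger operators with any number of parallel walls along a rational edge, in any common gap of the two bulk operators. For these, the condition in part (2) reads $\int u\,\psi_+^2\ne0$.

Finally we let the disorder fill the plane. Let $\Sigma=\R$, and suppose that $H_0$ has bulk operators $H_\pm$. Fix a vector $\mathbf v=(\mathrm v_1,\mathrm v_2)$ with $\mathrm v_2\ne0$, and set
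\[
\widetilde H_\omega:=H_0+\sum_{n,j\in\Z}\omega_{n,j}\,u_n(\cdot-j\mathbf v).
\]
The $\omega_{n,j}$ are independent and have the same law as before. Let $M_0$ be the supremum of the norm of this sum over all configurations with values in $S$.

\begin{theorem}[Disorder in the whole plane]\label{th:plane}
Suppose that $0\in S$ and $\dist(I,\sigma(H_+)\cup\sigma(H_-))\ge M_0$. If Assumption \ref{as:gap} holds for the single row \eqref{eq:model}, then $\widetilde H_\omega$ is localized in $I$.
\end{theorem}

\begin{remark}
Our proof gives no useful bound on the localization length, and it does not cover singular laws such as Bernoulli disorder. We do not know whether the set $\mathcal E$ can always be taken empty.
\end{remark}

\section{Proof of Theorem \ref{th:main} on localization in the bulk gap (strategy)}\label{sec:strategy}

We first move the gap from $E_*$ to other energies. Let $\omega$ be a periodic sequence, with a chosen period, and let $E$ be regular for $H_\omega$. We say that $u$ \emph{backscatters} at $(\omega,E)$ if $\ip{\psi_a}{u\psi_b}\ne0$ for two modes of $H_\omega$ at energy $E$ with $v_a>0>v_b$.

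\begin{proposition}[A gap forces backscattering]\label{prop:back}
Let $\omega$ be periodic and let $E_*\in I\setminus\sigma(H_\omega)$. Then $u$ backscatters at $(\omega,E)$ for all but countably many $E\in I\cap\sigma(H_\omega)$.
\end{proposition}

\begin{proposition}[Removal of two modes]\label{prop:remove}
Suppose that $u$ backscatters at $(\omega,E)$. Then there are periodic sequences $\omega'$, with $\omega'-\omega$ rational-valued and arbitrarily small in $\ell^\infty$, such that
\[
N(H_{\omega'},E)\le N(H_\omega,E)-2 .
\]
\end{proposition}

Both propositions are proved in Appendix \ref{ap:gaps}. Define the relatively closed set
\begin{equation}\label{eq:E}
\mathcal E:=\{E\in I:\ E\in\sigma(H_\omega)\text{ for every periodic }\omega\in S^\Z\}.
\end{equation}

\begin{corollary}\label{cor:countable}
Under Assumption \ref{as:gap}, the set $\mathcal E$ is countable.
\end{corollary}

\begin{proof}
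Let $\mathcal Q$ be the set of periodic sequences $\omega$ with rational values in the interior of $S$ and with $E_*\notin\sigma(H_\omega)$. It is countable. It is not empty, since it contains small perturbations of $\omega^*$. Discard from $I$ every energy which, for some $\omega\in\mathcal Q$, is not regular or is an exception in Proposition \ref{prop:back}. Only countably many energies are discarded.

For a remaining energy $E$, choose $\omega\in\mathcal Q$ which minimizes $N(H_\omega,E)$. If the minimum were positive, $u$ would backscatter at $(\omega,E)$. Proposition \ref{prop:remove} would then give an element of $\mathcal Q$ with fewer modes. So $N(H_\omega,E)=0$ and $E\notin\mathcal E$.
\end{proof}

The second half of the argument is the following criterion, proved in Appendix \ref{ap:loc}. We state it in the generality needed for Theorem \ref{th:plane}.

\begin{proposition}[Rare barriers localize]\label{prop:loc}
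Let $H_*=H_0+V_*$, where $V_*$ is any potential, and let $E_0\in\R\setminus\sigma(H_*)$. Let $u_n$, $n\in\Z$, be profiles with $u_{n+q}(x,y)=u_n(x-1,y)$ for some $q\ge1$. Let $D_n$ be independent, uniformly bounded real random variables with uniformly bounded densities, such that
\begin{equation}\label{eq:small}
\inf_n\PP(|D_n|<\eta)>0\quad\text{for every }\eta>0 .
\end{equation}
Then there is an open interval $J\ni E_0$ in which $H=H_*+\sum_nD_nu_n$ satisfies part (1) of Definition \ref{def:loc}, and \eqref{eq:dyn} holds for all Borel sets $K\subset J$. The interval and the constants in \eqref{eq:dyn} depend on $V_*$ only through bounds for $\|V_*\|$ and $1/\dist(E_0,\sigma(H_*))$.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{th:main}]
Let $E_0\in I\setminus\mathcal E$, and choose a periodic $\omega^0\in S^\Z$ with $E_0\notin\sigma(H_{\omega^0})$. Apply Proposition \ref{prop:loc} with $H_*=H_{\omega^0}$ and $D_n=\omega_n-\omega^0_n$. Condition \eqref{eq:small} holds because $\omega^0$ takes finitely many values, all in $S$. Countably many of the resulting intervals cover $I\setminus\mathcal E$, and finitely many cover a compact subset. This proves part (2) of Definition \ref{def:loc}, and part (1) outside $\mathcal E$.

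Since $\mathcal E$ is countable, it remains to show that a fixed $E$ is almost surely not an eigenvalue. The spectral averaging bound \eqref{eq:average}, which holds at all energies, gives
\[
\EE\|\one_{\{E\}}(H_\omega)u^{1/2}\phi\|^2\le\eps^2\,\EE\|(H_\omega-E-i\eps)^{-1}u^{1/2}\phi\|^2\le C\eps\|\phi\|^2
\]
for all $\eps>0$. Letting $\phi$ run through a countable dense set, we get $u^{1/2}\one_{\{E\}}(H_\omega)=0$ almost surely. By (P3), $\one_{\{E\}}(H_\omega)=0$.
\end{proof}

\section{The cases of zero spectral flow and of disorder in the whole plane}

\subsection{Proof of Theorem \ref{th:flow}}

Part (2) is Proposition \ref{prop:remove} with $\omega=0$. If Assumption \ref{as:gap} holds, then computing the flow for $H_{\omega^*}$ at $E_*$ gives $\nu=0$. The assumption is clearly stable under small changes of $u$. It remains to prove density when $\nu=0$.

Profiles with $u^0\ge\eta e^{-\alpha|\bx|}$ for some $\eta>0$ are dense. Fix such a $u^0$ and let $0<\eps<\eta$. Let $\mathcal W$ be a countable set of compactly supported continuous potentials which is a vector space over $\mathbb Q$ and is invariant under integer translations in $x$. Take it large enough to approximate any such potential uniformly, with supports in a fixed compact set. Consider the countable family of pairs $(u,\omega)$ such that
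\begin{itemize}
\item $u=u^0+w$ with $w\in\mathcal W$ and $\|e^{\alpha|\bx|}w\|_\infty<\eps$;
\item $\omega$ is periodic, with rational values in the interior of $S$.
\end{itemize}
Choose $E\in I$ which is regular for all the corresponding operators and all their periods. Then choose a pair, of period $P$ say, which minimizes the number $N$ of modes at $E$. It suffices to show that $N=0$.

Suppose that $N>0$. Since $\nu=0$, there are a right-moving mode $\psi_+$ and a left-moving mode $\psi_-$. By (P3), there is a ball on which neither vanishes. So $\ip{\psi_+}{w^0\psi_-}\ne0$ for some $w^0\in\mathcal W$. Put
\[
w(x,y):=w^0(x,y)-w^0(x-P,y).
\]
Then $\sum_n\omega_nw(x-n,y)=0$. Replacing $u$ by $u+tw$ therefore changes neither $H_\omega$ nor its modes. On the other hand,
\[
\ip{\psi_+}{w\psi_-}=(1-e^{i(k_--k_+)})\ip{\psi_+}{w^0\psi_-}\neq0,
\]
because $k_+\ne k_-$ at a regular energy. Hence $u+tw$ backscatters at $(\omega,E)$ for small rational $t\neq0$. Proposition \ref{prop:remove} now gives a pair in the family with fewer modes, a contradiction. \qed

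\subsection{Proof of Theorem \ref{th:plane}}

Let $\mathcal E$ be the countable set \eqref{eq:E} for the single row. Let $E_0\in I\setminus\mathcal E$, and choose a periodic $\omega^0\in S^\Z$ with $E_0\notin\sigma(H_{\omega^0})$. Since $I$ is open,
\[
g:=\min\big\{\dist(E_0,\sigma(H_{\omega^0})),\ \dist(E_0,\sigma(H_+)\cup\sigma(H_-))-M_0\big\}>0 .
\]
Let $W$ be the part of the random potential which comes from the rows with $|j\mathrm v_2|>2\ell$, and let $H_*=H_{\omega^0}+W$. Note that $\|W\|\le M_0$, as $0\in S$.

We show that $H_*$ has a gap at $E_0$, by a partition of unity as in the energy estimate of \cite{LWW}. Write $1=\theta_-^2+\theta_0^2+\theta_+^2$ with smooth functions of $y$ whose derivatives are $O(1/\ell)$. Here $\theta_0$ is supported in $\{|y|\le\ell\}$ and $\theta_\pm$ in $\{\pm y\ge\ell/2\}$. On these supports, the coefficients of $H_*$ differ by $o(1)$ from those of $H_{\omega^0}$ and of $H_\pm+W$ respectively, as $\ell\to\infty$. These differences and the commutators $[H_*,\theta_i]$ are $o(1)$ relative to the graph norm of $H_*$. Hence, uniformly in $W$,
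\[
g\|\theta_i\psi\|\le\|\theta_i(H_*-E_0)\psi\|+o(1)\big(\|\psi\|+\|(H_*-E_0)\psi\|\big).
\]
Summing the squares gives $\dist(E_0,\sigma(H_*))\ge g/2$ for a large fixed $\ell$.

Now condition on the rows in $W$. Finitely many rows remain, say $q$, and we list their impurities in one sequence, cell by cell. Let the $D_n$ be their couplings, with $\omega^0$ subtracted in the row $j=0$. Proposition \ref{prop:loc} applies, with an interval and constants independent of $W$. We average over $W$ and finish as in the proof of Theorem \ref{th:main}. \qed

\appendix

\section{Opening gaps (proofs of Propositions \ref{prop:back} and \ref{prop:remove})}\label{ap:gaps}

In this appendix $H=H_\omega$ has period $P$.

\subsection{Proof of Proposition \ref{prop:back}}

Let $E\in I\cap\sigma(H)$ be regular. We show that $u$ backscatters at all regular $E'\ne E$ near $E$. The regular exceptions are then isolated, hence countable. We treat $E>E_*$; the other case is symmetric.

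Take a band $e$ with $e(k_0)=E$ and follow it in the direction in which it decreases. It cannot reach $E_*$, and it continues analytically as long as it stays in $[E_*,E]\subset I$. It must return to the height $E$. Otherwise it would stay in $(E_*,E)$ on a half-line. Only finitely many band germs at $k_0$ have values in $[E_*,E]$, so two of the germs $e(\cdot+2\pi j)$ would coincide. Then $e$ would be periodic, and would return after all.

We thus have a band $e$, analytic near an interval $[k_-,k_+]$, such that
\[
e(k_\pm)=E,\qquad e<E\ \text{ on }(k_-,k_+),\qquad e'(k_-)<0<e'(k_+).
\]
Choose normalized eigenfunctions $\psi_k$ analytically along this band, and put
\[
\beta(k,k'):=\ip{\psi_k}{u\psi_{k'}} .
\]
This function is real analytic, because $u$ decays exponentially. By (P3), $\beta(k,k)>0$. Near $(k_-,k_+)$, the set $\Gamma=\{e(k)=e(k')\}$ is an analytic arc, parametrized by the common energy $E'$. At a regular energy, all modes with the same phase move in the same direction. So it suffices to show that $\beta$ does not vanish identically on this arc.

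Suppose that it does, and consider the compact set
\[
Z:=\Gamma\cap\{\beta=0\}\cap T,\qquad T:=\{k_-\le k\le k'\le k_+\}.
\]
The set $Z$ misses the diagonal. On the other two sides of the triangle $T$, the equation $e(k)=e(k')$ holds only at the corners. Thus $Z$ meets $\partial T$ only at $(k_-,k_+)$. Exactly one half-arc of $Z$ leaves this point, namely the one with $E'<E$.

Near an interior point of $T$ on $\Gamma$, analytic changes of the variables $k$ and $k'$ bring the equation of $\Gamma$ to the form $s^p=\pm s'^{\,p'}$. Its solution set is either the point alone, or the union of one or two arcs passing through the point. Each arc has an injective analytic parametrization $t\mapsto(\pm t^{p'/r},\pm t^{p/r})$, where $r=\gcd(p,p')$. On each arc, $\beta$ either vanishes identically or has isolated zeros. So an even number of half-arcs of $Z$ leave every interior point.

It follows that $Z$ is a finite graph with exactly one vertex of odd degree. This is impossible, since the sum of the degrees is twice the number of edges. \qed

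\subsection{A lemma on matrix pencils}

\begin{lemma}\label{lem:borg}
Let $\mathsf V,\mathsf A,\mathsf U$ be Hermitian matrices on $\CC^{N_+}\oplus\CC^{N_-}$. Suppose that $\mathsf V$ and $\mathsf A$ are block diagonal, that $\mathsf A>0$, and that $\mathsf V$ is positive definite on the first summand and negative definite on the second. If $\mathsf U$ is not block diagonal, then for some $t\in\R$ the polynomial $\xi\mapsto\det(\xi\mathsf V+t\mathsf A+\mathsf U)$ has a nonreal root.
\end{lemma}

\begin{proof}
After a block diagonal congruence, $\mathsf V=1\oplus(-1)$ and $\mathsf A=\diag(d_a)$ with $d_a>0$. Suppose the conclusion fails. Then $\mathsf V(z\mathsf A+\mathsf U)$ has only real eigenvalues for real $z$.

For $\im z>0$ it has no real eigenvalue $\xi$, because $z\mathsf A+\mathsf U-\xi\mathsf V$ has positive definite imaginary part. So the sum $F(z)$ of its eigenvalues in the upper half-plane is holomorphic for $\im z>0$. We have $|F(z)|\le C(1+|z|)$, and $\im F(z)\to0$ as $z$ approaches the real axis. By the reflection principle and Liouville's theorem, $F$ is affine.

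On the other hand, second order perturbation theory gives, as $z\to i\infty$,
\[
F(z)=z\sum_{a\le N_+}d_a+\sum_{a\le N_+}\mathsf U_{aa}-\frac1z\sum_{a\le N_+<b}\frac{|\mathsf U_{ab}|^2}{d_a+d_b}+O(|z|^{-2}).
\]
The coefficient of $1/z$ must vanish, so $\mathsf U$ is block diagonal.
\end{proof}

\subsection{Proof of Proposition \ref{prop:remove}}

Let $\psi_1,\dots,\psi_N$ be the modes at $E$, and let $\mathsf V=\diag(v_a)$.

\subsubsection{Choice of the perturbation}
To a finite real combination $W=\sum t_nu_n$ we associate the matrix $\mathsf M(W)_{ab}=\ip{\psi_a}{W\psi_b}$. These matrices form a finite-dimensional real vector space $\mathcal L$. Let $\mathsf U=\mathsf M(u)$. Then
\[
\mathsf M(u_{jP})_{ab}=e^{ij(k_b-k_a)}\mathsf U_{ab}.
\]
Averaging over $j$ shows that $\mathcal L$ contains the matrix $\mathsf A$ with entries $\mathsf U_{ab}\one_{k_a=k_b}$. It is positive definite by (P3). Since $E$ is regular, $\mathsf A$ is block diagonal for the splitting into right-moving and left-moving modes. By hypothesis, $\mathsf U$ is not.

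By Lemma \ref{lem:borg}, we can choose $W$ so that
\[
p(\xi):=\det(\xi\mathsf V+\mathsf M(W))
\]
has a nonreal root. This is an open condition, so we may take the $t_n$ rational. As $p$ is a real polynomial of degree $N$, it has at most $N-2$ real roots, counted with multiplicity.

Let $\eps>0$ be small and rational. By Dirichlet's approximation theorem, there is an integer $Q\ge1$ with $\dist(Qk_a,2\pi\Z)\le\eps^2$ for all $a$. Define $\omega'$ by
\[
H_{\omega'}=H+\eps\sum_{j\in\Z}W(x-jQP,y).
\]
It has period $QP$, and $\|\omega'-\omega\|_\infty\le\eps\sum|t_n|$.

\subsubsection{Reduction to an $N\times N$ matrix}
Let $B$ denote multiplication by $e^{-\alpha|\bx|/2}$. We regard it as an injective map from quasi-periodic functions into $\mathcal H$, and write $B_k$ for its restriction to the space of the fiber $H(k)$. Put $Y=e^{\alpha|\bx|}W$, which is bounded. Let $f_a=B\psi_a$, and define $\Phi\colon\CC^N\to\mathcal H$ by $\Phi b=\sum b_af_a$. Then $\Phi$ is injective and $\Phi^*Y\Phi=\mathsf M(W)$.

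The function $B_k(H(k)-E)^{-1}B_k^*$ is $2\pi$-periodic, and it is real analytic apart from simple poles at the $k_a$. The mode $\psi_a$ contributes $f_af_a^*/v_a$ to the residue. Therefore
\[
B_k(H(k)-E)^{-1}B_k^*=\sum_a\frac{f_af_a^*}{2v_a}\cot\frac{k-k_a}2+\mathcal K(k),
\]
where $\mathcal K$ is periodic, bounded and holomorphic in a strip about the real axis.

For the period $QP$, the fiber of $H$ with phase $\theta$ is the direct sum of the $Q$ fibers $H(k)$ with $Qk\equiv\theta$ modulo $2\pi$. Its resolvent, placed between $B$ and $B^*$, is the average of the last display over these $k$. By the identity $\frac1Q\sum_{j=0}^{Q-1}\cot(s+\pi j/Q)=\cot Qs$, this average equals
\begin{equation}\label{eq:cot}
\sum_a\frac{f_af_a^*}{2v_a}\cot\theta_a+\mathcal K_Q(\theta),\qquad\theta_a:=\frac{\theta-Qk_a}2 .
\end{equation}
Here $\mathcal K_Q$ is holomorphic and bounded in a fixed strip, uniformly in $Q$.

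Let $\theta\in(-\pi,\pi]$ and $\psi\in\ker(H_{\omega'}(\theta)-E)$. Then $(H-E)\psi=-B^*h$, where $h=\eps YB\psi$. By \eqref{eq:cot}, there is $b\in\CC^N$ such that
\begin{equation}\label{eq:system}
B\psi=\Phi b-\mathcal K_Q(\theta)h,\qquad 2v_a\sin\theta_a\;b_a=-\cos\theta_a\;\ip{f_a}{h}.
\end{equation}
This remains true when some $\sin\theta_a$ vanish. Indeed, solvability then gives $\ip{f_a}h=0$ for those $a$. On such $h$, the regular part of \eqref{eq:cot} and the reduced resolvent differ by a combination of the same $f_a$. This combination is absorbed into $\Phi b$, together with the component of $\psi$ in the kernel of $H-E$.

The first equation in \eqref{eq:system} gives $h=\eps(1+\eps Y\mathcal K_Q(\theta))^{-1}Y\Phi b$. So the linear map $\psi\mapsto b$ is injective, and
\[
\Phi^*h=\eps\,\mathsf M_\eps(\theta)b,\qquad \mathsf M_\eps(\theta)=\mathsf M(W)+O(\eps),
\]
with $\mathsf M_\eps$ holomorphic in the strip.

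\subsubsection{Counting the modes}
The second equation in \eqref{eq:system} forces $b=0$ unless $|\theta|\le C\eps$. For $\theta=\eps\xi$ with $|\xi|\le C$, it reads $\mathsf T_\eps(\xi)b=0$, where
\[
\mathsf T_\eps(\xi):=\diag\big(2\eps^{-1}v_a\tan\theta_a\big)+\mathsf M_\eps(\eps\xi).
\]
By the choice of $Q$, we have $\mathsf T_\eps(\xi)\to\xi\mathsf V+\mathsf M(W)$ as $\eps\to0$, locally uniformly in $\xi\in\CC$. By Rouch\'e's theorem, for small $\eps$ the function $\det\mathsf T_\eps$ has at most $N-2$ zeros in $[-C,C]$, counted with multiplicity. The dimension of $\ker\mathsf T_\eps(\xi)$ is at most the order of the zero at $\xi$. Hence $N(H_{\omega'},E)\le N-2$. \qed

\section{From gaps to localization (proof of Proposition \ref{prop:loc})}\label{ap:loc}

In this appendix $\chi_n$ denotes the indicator function of $\{n\le qx<n+1\}$. This affects only the constants in \eqref{eq:dyn}. Let $0<r\le\frac12\dist(E_0,\sigma(H_*))$ and $J=(E_0-\frac r2,E_0+\frac r2)$. Put $w_n=u_n^{1/2}$. For $\Lambda\subset\Z$ define
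\[
V_\Lambda=\sum_{n\in\Lambda}D_nu_n,\qquad R_\Lambda=(H_*+V_\Lambda-z)^{-1},\qquad G_\Lambda(n,m)=w_nR_\Lambda w_m .
\]
We write $R_*$ and $G_*$ when $\Lambda$ is empty. All estimates below are uniform in $\Lambda$, and in $z$ with $|z-E_0|\le r$ and $\im z>0$.

We need two facts about $R_*$, both valid on the whole disc $|z-E_0|\le r$. By (P2) and the decay of the profiles, there is $\mu>0$ such that
\begin{equation}\label{eq:CT}
\|G_*(n,m)\|\le Ce^{-\mu|n-m|},
\end{equation}
and the same holds with $\chi_n$ or $\chi_m$ in place of $w_n$ or $w_m$. Next, by (P1), the operators $(H_0\pm i)^{-1}w_n$ are translates of finitely many compact operators. So for each $\eps>0$ there are orthogonal projections $\Pi_n$, of finite rank bounded uniformly in $n$, such that
\begin{equation}\label{eq:compact}
\|R_*w_n(1-\Pi_n)\|+\|(1-\Pi_n)w_nR_*\|\le\eps .
\end{equation}

\subsection{A priori bounds}

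\begin{lemma}\label{lem:herglotz}
Let $A$ be self-adjoint on $\mathcal H$, and let $w$ be a bounded operator from $\mathcal H$ to a Hilbert space. For $\im z>0$ and $\|\phi\|=1$, put $F(t)=\ip{\phi}{w(A-tw^*w-z)^{-1}w^*\phi}$. Then
\[
\int_\R\big(\im F(t)+|F(t)|^{1/2}\big)\frac{dt}{1+t^2}\le3\pi .
\]
\end{lemma}

\begin{proof}
For $\im t\ge0$ the function $F$ is bounded and holomorphic, and $\im F\ge0$. Let $\psi=(A-iw^*w-z)^{-1}w^*\phi$. Taking the imaginary part of $\ip{\psi}{w^*\phi}$ gives $\|w\psi\|^2\le\|w\psi\|$, so $|F(i)|\le1$. Now apply the Poisson formula at $t=i$ to the harmonic functions $\im F$ and $\re\sqrt{-iF}\ge|F|^{1/2}/\sqrt2$.
\end{proof}

Taking $w=w_a$ gives, for every $z$ in the upper half-plane,
\begin{equation}\label{eq:average}
\EE\big[\im z\,\|(H-z)^{-1}w_a\phi\|^2\ \big|\ D_b,\ b\ne a\big]\le C\|\phi\|^2 .
\end{equation}

\begin{lemma}\label{lem:apriori}
$\EE\|G_\Lambda(n,m)\|^{1/2}\le C$ for all $n,m\in\Z$. The constant depends on the laws of the $D_n$ only through the bounds on $|D_n|$ and on the densities.
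\end{lemma}

\begin{proof}
Let $a,b\in\Lambda$. If $a=b$, use Lemma \ref{lem:herglotz} with $w=w_a$. If $a\neq b$, use it with $w\psi=(w_a\psi,w_b\psi)$, integrating first along the lines on which $D_a-D_b$ is constant. By polarization, $\EE|\ip{\phi}{G_\Lambda(a,b)\phi'}|^{1/2}\le C$ for all unit vectors $\phi,\phi'$. Hence $\EE\|\Pi_aG_\Lambda(a,b)\Pi_b\|^{1/2}\le C_\eps$.

The resolvent identity
\begin{equation}\label{eq:second}
R_\Lambda=R_*-R_*V_\Lambda R_*+R_*V_\Lambda R_\Lambda V_\Lambda R_*
\end{equation}
gives
\[
\|G_\Lambda(n,m)\|\le C+C\sum_{a,b\in\Lambda}\|G_*(n,a)G_\Lambda(a,b)G_*(b,m)\| .
\]
Insert $1=\Pi_a+(1-\Pi_a)$ and $1=\Pi_b+(1-\Pi_b)$ on the two sides of $G_\Lambda(a,b)$. By \eqref{eq:CT} and \eqref{eq:compact}, $\|G_*(n,a)(1-\Pi_a)\|\le C\eps^{1/2}e^{-\mu|n-a|/2}$, and similarly on the other side.

The quantity $X=\sup_{n,m}\EE\|G_\Lambda(n,m)\|^{1/2}$ is finite, as $\im z>0$. We have shown that $X\le C_\eps'+C\eps^{1/4}X$. It remains to fix $\eps$ small.
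\end{proof}

\subsection{Splitting the edge at one point}

Let $n<p\le m$; the case $n>m$ is symmetric throughout. Write $\Lambda_-=\Lambda\cap(-\infty,p)$ and $\Lambda_+=\Lambda\setminus\Lambda_-$, and abbreviate the subscripts $\Lambda_\pm$ to $\pm$. Define
\begin{align*}
\xi_-&=e^{-\mu(p-n)}+\sum_{b<p}e^{-\mu(p-b)}\|G_-(n,b)\|,\\
\xi_+&=e^{-\mu(m-p)}+\sum_{a\ge p}e^{-\mu(a-p)}\|G_+(a,m)\|,\\
\zeta&=1+\sum_{b<p\le a}e^{-\mu(a-b)}\|G_\Lambda(a,b)\| .
\end{align*}
The identities $R_-=R_*-R_-V_-R_*$ and $R_+=R_*-R_*V_+R_+$ give, for $b<p\le a$,
\[
\|G_-(n,a)\|\le C\xi_-e^{-\mu(a-p)},\qquad\|G_+(b,m)\|\le C\xi_+e^{-\mu(p-b)} .
\]
We insert these bounds into
\[
R_\Lambda=R_--R_-V_+R_++R_-V_+R_\Lambda V_-R_+
\]
and obtain $\|G_\Lambda(n,m)\|\le C\xi_-\zeta\,\xi_+$.

The variables $\xi_-$ and $\xi_+$ are independent. By Lemma \ref{lem:apriori}, the moments of order $1/2$ of $\xi_\pm$ and $\zeta$ are bounded. Write $[X]_s=(\EE\|X\|^s)^{1/s}$. H\"older's inequality yields
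\begin{equation}\label{eq:split}
[G_\Lambda(n,m)]_{s'}\le C[\xi_-]_s[\xi_+]_s,\qquad\frac1{s'}=\frac1s+2,\quad 0<s\le\tfrac12 .
\end{equation}
The constant does not grow with $|n-m|$. This is where we use that the edge is one-dimensional.

\subsection{Rare barriers}

\begin{lemma}\label{lem:barrier}
$[G_\Lambda(n,m)]_{1/4}\to0$ as $|n-m|\to\infty$, uniformly in $n$, $\Lambda$ and $z$.
\end{lemma}

\begin{proof}
Fix a small $\eta>0$ and condition on the random set
\[
\mathcal S=\{a:|D_a|<\eta\}\cup(\Z\setminus\Lambda).
\]
The $D_a$ remain independent. The events $\{|D_a|<\eta\}$ and their complements have probabilities bounded below, so the conditional densities are uniformly bounded. Thus Lemma \ref{lem:apriori} and \eqref{eq:split} hold conditionally, with constants $C_\eta$.

Suppose that $\mathcal S$ contains all integers of $[p-\ell,p)$, where $n\le p-\ell$ and $p\le m$. Let $g(b)=\EE[\|G_-(n,b)\|^{1/2}\mid\mathcal S]\le C_\eta$. For $p-\ell\le b<p$, the identity $R_-=R_*-R_-V_-R_*$ gives
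\[
g(b)\le C_\eta e^{-\mu(b-p+\ell)/2}+C\eta^{1/2}\sum_{p-\ell\le a<p}e^{-\mu|a-b|/2}g(a),
\]
where $C$ does not depend on $\eta$. Multiply by $e^{\mu(b-p+\ell)/4}$ and take the maximum over $b$. If $\eta$ was chosen small enough, the sum is absorbed, and $g(b)\le2C_\eta e^{-\mu(b-p+\ell)/4}$. Hence $\EE[\xi_-^{1/2}\mid\mathcal S]\le C_\eta e^{-\mu\ell/4}$. By \eqref{eq:split},
\[
\EE[\|G_\Lambda(n,m)\|^{1/4}\mid\mathcal S]\le C_\eta e^{-\mu\ell/8}.
\]
For every other $\mathcal S$, this conditional expectation is at most $C_\eta$. For fixed $\ell$, condition \eqref{eq:small} shows that a suitable $p$ exists with probability tending to one as $m-n\to\infty$. Since $\ell$ is arbitrary, the lemma follows.
\end{proof}

\subsection{Exponential decay of the Green function}

\begin{lemma}\label{lem:decay}
There is $\gamma\in(0,\mu)$ such that
\[
\PP\big(\|G_\Lambda(n,m)\|>e^{-\gamma|n-m|}\big)\le C\varpi(|n-m|).
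\]
\end{lemma}

\begin{proof}
Let $s_k=1/(2k+4)$ and $L_k=2^kL_0$. The integer $L_0$ and a number $\lambda\in(0,\mu/2]$ will be chosen below. Let $A_k$ be the least number $A\ge1$ such that
\[
[G_\Lambda(n,m)]_{s_k}\le Ae^{-\lambda\min(|n-m|,L_k)}\quad\text{for all }n,m,\Lambda,z .
\]
Since $t\mapsto t^{s_k}$ is subadditive and $\lambda\le\mu/2$, summing a geometric series gives
\[
[\xi_-]_{s_k}\le(C/s_k)^{1/s_k}A_ke^{-\lambda\min(p-n,L_k)},
\]
and likewise for $\xi_+$ with $m-p$. For $p=\lceil(n+m)/2\rceil$ we have
\[
\min(p-n,L_k)+\min(m-p,L_k)=\min(m-n,L_{k+1}).
\]
So \eqref{eq:split}, together with Lemma \ref{lem:apriori} for $n=m$, gives $A_{k+1}\le(C/s_k)^{2/s_k}A_k^2$. The series $\sum_k2^{-k}s_k^{-1}\log(C/s_k)$ converges. Therefore
\[
\log A_k\le2^k(\log A_0+C_1),
\]
with $C_1$ independent of $\lambda$ and $L_0$.

Let $C_0\ge1$ be a bound for all $[G_\Lambda(n,m)]_{1/4}$. Put $\tau=2(\log(2C_0)+C_1)$ and $\lambda=\tau/L_0$. By Lemma \ref{lem:barrier}, there is $d$ such that $[G_\Lambda(n,m)]_{1/4}\le e^{-\tau}$ for $|n-m|\ge d$. Choose $L_0$ so large that $\lambda\le\mu/2$ and $e^{\lambda d}\le2$. Then $A_0\le2C_0$, and so $\log A_k\le\lambda L_k/2$.

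For $L_k\le|n-m|<L_{k+1}$ we conclude that $[G_\Lambda(n,m)]_{s_k}\le e^{-\lambda|n-m|/4}$. In this range $s_k\ge c/\log(2+|n-m|)$. Markov's inequality gives the claim with $\gamma=\lambda/8$.
\end{proof}

\subsection{Conclusion of the proof}

Let $n\in\Z$, let $L$ be a large integer, and put $\Lambda=[n-L,n+L]\cap\Z$ and $\eps=e^{-\gamma L/4}$. Divide $J$ into $O(1/\eps)$ intervals $J_j$ of length at most $\eps$, with midpoints $E_j$, and let $z_j=E_j+i\eps$. Call $J_j$ \emph{good} if, at $z=z_j$ and for all $a,b\in\Lambda$,
\[
\|G_\Lambda(a,b)\|\le\eps^{-1/8},\qquad\text{and}\qquad\|G_\Lambda(a,b)\|\le e^{-\gamma|a-b|}\ \text{ if }|a-b|\ge L/3 .
\]
This event depends only on the $D_a$ with $a\in\Lambda$. By Lemmas \ref{lem:apriori} and \ref{lem:decay}, its complement has probability at most $C\varpi(L)$. Let $\mathcal B_{n,L}$ be the union of the bad intervals.

\subsubsection{Good energies have little weight near $n$}
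Let $J_j$ be good. By \eqref{eq:second} and \eqref{eq:CT}, at $z=z_j$ and for large $L$,
\[
\|R_\Lambda\|\le CL^2\eps^{-1/8}\le\eps^{-1/4},\qquad
\|\chi_nR_\Lambda V_{\Z\setminus\Lambda}\|\le CL^2\eps^{-1/8}e^{-\gamma L/3}\le\eps .
\]
For the second bound, note that one of $|n-a|$, $|a-b|$ and $\dist(b,\Z\setminus\Lambda)$ is always at least $L/3$. On the domain of $H$ we have
\[
\chi_n=\chi_nR_\Lambda(H-z_j)-\chi_nR_\Lambda V_{\Z\setminus\Lambda}.
\]
Hence $\|\chi_n\one_{J_j}(H)\|\le3\eps^{3/4}$. Summing the squares over the good intervals gives
\begin{equation}\label{eq:good}
\|\chi_n\one_{J\setminus\mathcal B_{n,L}}(H)\|^2\le C\eps^{1/2}=Ce^{-\gamma L/8}.
\end{equation}

\subsubsection{Bad energies have little weight far from $n$}
Let $\phi=\chi_m\phi$ be a unit vector with $|n-m|\ge2L$. The vectors $\phi_a=w_a(H_*-z_j)^{-1}\phi$ are nonrandom, and $\|\phi_a\|\le Ce^{-\mu|a-m|}$. By the resolvent identity,
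\[
\|\one_{J_j}(H)\phi\|\le2\eps\|(H-z_j)^{-1}\phi\|\le C\eps+C\sum_{a}\eps\|(H-z_j)^{-1}w_a\phi_a\| .
\]
We estimate the second moment of each summand on the event that $J_j$ is bad, using \eqref{eq:average}. If $a\notin\Lambda$, the event does not involve $D_a$, and we get $C\eps\varpi(L)\|\phi_a\|^2$. If $a\in\Lambda$, we get $C\eps\|\phi_a\|^2$, and in this case $|a-m|\ge L$. By Minkowski's inequality,
\[
\EE\big[\one_{\{J_j\text{ bad}\}}\|\one_{J_j}(H)\phi\|^2\big]\le C\eps\varpi(L).
\]
Summing over $j$, we obtain
\begin{equation}\label{eq:bad}
\EE\|\one_{\mathcal B_{n,L}}(H)\phi\|^2\le C\varpi(L).
\end{equation}
For $K\subset J$ and every $t$,
\[
\|\chi_ne^{-itH}\one_K(H)\phi\|\le\|\chi_n\one_{J\setminus\mathcal B_{n,L}}(H)\|+\|\one_{\mathcal B_{n,L}}(H)\phi\| .
\]
With $L=\lfloor|n-m|/2\rfloor$, the bounds \eqref{eq:good} and \eqref{eq:bad} prove \eqref{eq:dyn}.

\subsubsection{Pure point spectrum and decay of eigenfunctions}
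For large $|n|$, let $\mathcal B_n=\mathcal B_{n,\lfloor|n|/4\rfloor}$. Apply \eqref{eq:bad} to a countable total family of vectors $\phi$. By the Borel--Cantelli lemma for their spectral measures, the spectral projection of $\limsup_{|n|\to\infty}\mathcal B_n$ almost surely vanishes. So $\one_J(H)$ is the strong limit, as $\ell\to\infty$, of the projections
\[
P_\ell:=\one_{J\setminus\bigcup_{|n|\ge\ell}\mathcal B_n}(H),
\]
and each eigenspace with eigenvalue in $J$ lies in the range of some $P_\ell$. By \eqref{eq:good},
\begin{equation}\label{eq:tail}
\|\chi_nP_\ell\|\le Ce^{-c|n|}\quad\text{for }|n|\ge\ell .
\end{equation}

Next, $\chi_n\one_J(H)$ is compact for every $n$. To see this, iterate the identity $1=(H_*-E_0)^{-1}(H-E_0-V_\Z)$ on the range of $\one_J(H)$. This gives the norm convergent series
\[
\one_J(H)=-\sum_{j\ge0}(H_*-E_0)^{-j-1}V_\Z\,(H-E_0)^j\one_J(H).
\]
Each $\chi_n(H_*-E_0)^{-j-1}V_\Z$ is compact, by (P1) and (P2).

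Together with \eqref{eq:tail}, this shows that $P_\ell=\sum_n\chi_nP_\ell$ is compact, hence of finite rank. So the spectrum in $J$ is pure point. By \eqref{eq:tail}, each eigenfunction $\psi$ with eigenvalue $E\in J$ satisfies $e^{c|x|}\psi\in\mathcal H$. Finally, $\psi=-(H_*-E)^{-1}V_\Z\psi$, and $V_\Z$ decays exponentially in $y$. So (P2) gives $e^{c|y|}\psi\in\mathcal H$. By the Cauchy--Schwarz inequality, $e^{c|\bx|/2}\psi\in\mathcal H$. \qed

\end{document}
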